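\documentclass[11pt]{article}

\usepackage[margin=1.08in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=2pt}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\cc}{\mathfrak{c}}

\title{A classification theorem for the Lane--Emden system\\ of arbitrary order up to the critical hyperbola}
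\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\ge1$, $0<s<n/2$, and $p,q>0$. We determine all positive continuous solutions of the Lane--Emden system
\[
 (-\Delta)^su=v^p,\qquad(-\Delta)^sv=u^q\qquad\text{in }\R^n,
\]
understood in its potential form, in the closed range
\[
 \frac1{p+1}+\frac1{q+1}\ge\frac{n-2s}{n}.
\]
Solutions exist only in the case of equality, and there each of them is a translate of a rescaling of one Hardy--Littlewood--Sobolev ground state. Symmetry, boundedness and finite energy are conclusions of the theorem. This adds the critical hyperbola to the Liouville theorem of Mei and Wei, and extends to every order the classification obtained by Guo, Hu, Peng and Yuan for $s=1$. The proof measures asymmetry by a defect built from the source layers, and shows by a neck inequality that any two separated concentration points cost a fixed amount of defect. A layer argument in the radial variable then shows that radial solutions have finite energy. We also prove, for all exponents, that solutions whose energy grows sublinearly are radial.
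\end{abstract}

\section{Introduction}

For $n\ge1$ and $0<s<n/2$, let $K_s(x)=c_{n,s}|x|^{2s-n}$ be the fundamental solution of $(-\Delta)^s$. We study the system
\begin{equation}\label{eq:system}
 u=K_s*v^p,\qquad v=K_s*u^q\qquad\text{in }\R^n.
\end{equation}
A \emph{solution} will always be a pair of continuous functions $u,v:\R^n\to(0,\infty)$ satisfying \eqref{eq:system} at every point. On the critical hyperbola
\begin{equation}\label{eq:critical}
 \frac1{p+1}+\frac1{q+1}=\frac{n-2s}{n},
\end{equation}
the system is the Euler--Lagrange system of the Hardy--Littlewood--Sobolev (HLS) quotient
\begin{equation}\label{eq:HLS}
 \frac{\cB(F,G)}{\|F\|_{1+1/q}\|G\|_{1+1/p}},\qquad
 \cB(F,G)=\iint\frac{F(x)G(y)}{|x-y|^{n-2s}}\dd x\dd y .
\end{equation}
Lieb \cite{Lieb1983} proved that this quotient has a nonnegative maximizer, and Hang \cite{Hang2007} proved that maximizers are smooth, radial and decreasing about a point. After a translation and multiplication by constants, a maximizer therefore has the form $(U^q,V^p)$, where $(U,V)$ is a radial decreasing solution. We fix one such pair and call it the \emph{ground state}.

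The region below the hyperbola is now understood. The Lane--Emden conjecture, which is the case $s=1$, was proved in \cite{OpenAI2026}. Mei and Wei \cite{MeiWei2026} proved that there are no subcritical solutions for $n\ge2$ and $0<s<1$. Weighted and polyharmonic versions appear in \cite{LiLuZhang2026,Le2026}, and the theorem of Hu, Long and Zou \cite{HuLongZou2026} covers all $n\ge1$ and $0<s<n/2$. These Liouville theorems need a strict inequality, because the gap is used to absorb the errors.

On the hyperbola the question becomes one of classification. The scalar equation is conformally invariant, and its solutions were classified in \cite{CGS1989,ChenLiOu2006,Li2004}. For $p\ne q$ this invariance is lost. Solutions with $u\in L^{q+1}$ and $v\in L^{p+1}$ are known to be radial \cite{ChenLiOu2005,Hang2007}. The ground state is unique for $s=1$ \cite{HulshofVanderVorst1996}, and uniqueness of HLS extremizers is the subject of the recent preprint \cite{Lu2026}. Without an integrability hypothesis, the only classification along the whole hyperbola that we know of is that of Guo, Hu, Peng and Yuan \cite{GHPY2026} for $s=1$. Our main result treats every order.

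\begin{theorem}[Classification up to the critical hyperbola]\label{thm:main}
Let $n\ge1$, $0<s<n/2$, and let $p,q>0$ satisfy
\begin{equation}\label{eq:closed}
 \frac1{p+1}+\frac1{q+1}\ge\frac{n-2s}{n}.
\end{equation}
If $(u,v)$ is a solution of \eqref{eq:system}, then equality holds in \eqref{eq:closed}, and there are $x_0\in\R^n$ and $R>0$ such that
\[
 u(x)=R^{\frac n{q+1}}U(R(x-x_0)),\qquad v(x)=R^{\frac n{p+1}}V(R(x-x_0)).
\]
\end{theorem}

\begin{corollary}[Fractional PDE form]\label{cor:pde}
Let $n\ge2$, $0<s<1$, and assume \eqref{eq:closed}. Let $u,v\in C^{1,1}_{\rm loc}(\R^n)$ be positive, with $\int(u+v)(1+|x|)^{-n-2s}\dd x<\infty$, and suppose that $(-\Delta)^su=v^p$ and $(-\Delta)^sv=u^q$ in $\R^n$. Then the conclusion of Theorem~\ref{thm:main} holds.
\end{corollary}

\begin{proof}
By \cite[Proposition 1.1]{MeiWei2026}, every such pair satisfies \eqref{eq:system}.
\end{proof}

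One step of the proof remains valid above the hyperbola, and we state it separately.

\begin{theorem}[Symmetry under sublinear energy growth]\label{thm:symmetry}
Let $n\ge1$, $0<s<n/2$, and $p,q>0$. If a solution of \eqref{eq:system} satisfies
\[
 \liminf_{R\to\infty}\frac1R\int_{B_R}(u^{q+1}+v^{p+1})=0,
\]
then $u$ and $v$ are radial and decreasing about a common point.
\end{theorem}

\paragraph{Idea of the proof.}
Cut the superlevel sets of $u^q$ and $v^p$ into intervals parallel to a given direction. Two such intervals attract each other unless their midpoints are level. Summing this attraction gives a nonnegative defect, which vanishes only for radial solutions. Averaging over all directions bounds the defect by an integral of lower order than the energy. In the opposite direction, a virial identity shows that a solution which resembles a decaying radial one keeps decaying at the same rate for as long as it stays bounded. Consequently two separated concentration points always carry a fixed amount of defect. Counting such points shows that the energy in $B_R$ is $O(\log^2R)$, and Theorem~\ref{thm:symmetry} gives symmetry. It remains to exclude slowly decaying radial solutions and to compare the others with the ground state.

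\paragraph{Relation with earlier methods.}
The layer decomposition and the interval identity come from \cite{OpenAI2026} and, for Riesz kernels, from \cite{MeiWei2026}. We take from \cite{GHPY2026} the idea of keeping the midpoint term as a defect, and the plan of combining an isolation property with a covering argument to reach sublinear energy growth. That paper also contains Theorem~\ref{thm:symmetry} for bounded critical solutions with $s=1$. It identifies radial solutions by an ODE comparison, which has no counterpart for general $s$. The main new steps here are Lemma~\ref{lem:neck}, which gives isolation without any uniqueness or nondegeneracy statement, and Proposition~\ref{prop:radial}, which gives finite energy of radial solutions.

Moving layer intervals toward a hyperplane is the idea behind continuous Steiner symmetrization \cite{Brock1995,CHVY2019}. Our use of a Pohozaev identity in a neck is modeled on Schoen's analysis of isolated simple blow-up points; see \cite{Li1995}. For completeness we also prove uniqueness among radial solutions of finite energy. We have not been able to compare this last step with the text of \cite{Lu2026}, and we claim no priority for it.

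\paragraph{Organization.}
Section~\ref{sec:prelim} collects potential estimates. Section~\ref{sec:defect} introduces the defect, recovers the subcritical theorem, and proves Theorem~\ref{thm:symmetry}. Section~\ref{sec:neck} treats necks and Section~\ref{sec:radial} treats radial solutions. Section~\ref{sec:count} shows that every critical solution is radial, and Section~\ref{sec:unique} identifies it with the ground state.

\section{Scaling and potential estimates}\label{sec:prelim}

We write
\[
 \lambda=n-2s,\qquad a=\frac1{q+1},\qquad b=\frac1{p+1},\qquad f=u^q,\qquad g=v^p .
\]
Constants $c,C>0$ depend on $n,s,p,q$ and on the parameters indicated. In Sections~\ref{sec:radial} and~\ref{sec:unique} they may also depend on the functions under consideration.

\subsection{Scaling and source masses}

Since $K_s(x-y)\ge cR^{-\lambda}$ for $x,y\in B_R$, every solution satisfies $\inf_{B_R}u\ge cR^{2s(p+1)}(\inf_{B_R}u)^{pq}$. Letting $R\to\infty$ shows that $pq>1$. We may therefore multiply $u,v$ by constants and replace $K_s$ by $K(x)=|x|^{-\lambda}$. Put
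\[
 \alpha=\frac{2s(p+1)}{pq-1},\quad \beta=\frac{2s(q+1)}{pq-1},\quad
 N=(q+1)\alpha=(p+1)\beta=\frac{2s}{1-a-b},
\]
and
\[
 M=\max\{u^{1/\alpha},v^{1/\beta}\}.
\]
Then $q\alpha=\beta+2s$ and $p\beta=\alpha+2s$. The rescaled pair $(R^\alpha u(x_0+R\,\cdot),R^\beta v(x_0+R\,\cdot))$ is a solution, and its function $M$ is $RM(x_0+R\,\cdot)$. In the critical case,
\begin{equation}\label{eq:crit-exp}
 N=n,\qquad\alpha=na,\qquad\beta=nb,\qquad\alpha+\beta=\lambda .
\end{equation}

The same lower bound on the kernel gives $\int_{B_1}f\ge c(\int_{B_1}f)^{pq}$, so $\int_{B_1}f\le C$, and likewise for $g$. Rescaling and summing over dyadic annuli, as in \cite{MeiWei2026}, we obtain for all $x\in\R^n$ and $r>0$
\begin{gather}
 \int_{B_r(x)}f\le Cr^{n-q\alpha},\qquad\int_{B_r(x)}g\le Cr^{n-p\beta},\label{eq:mass}\\
 \int_{|y-x|>r}K(x-y)f(y)\dd y\le Cr^{-\beta},\qquad
 \int_{|y-x|>r}K(x-y)g(y)\dd y\le Cr^{-\alpha}.\label{eq:tail}
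\end{gather}
A Riesz potential is smooth away from its source and locally gains a fixed amount of H\"older regularity over it. Since $u,v>0$, iteration shows that solutions are smooth.

\subsection{Regions where the solution is bounded}

\begin{lemma}\label{lem:local}
Set $\underline u=\int(1+|y|)^{-\lambda}g$ and $\underline v=\int(1+|y|)^{-\lambda}f$.
\begin{enumerate}
\item If $M\le S$ on $B_1$, then $c\underline u\le u\le C_S\underline u$ and $c\underline v\le v\le C_S\underline v$ on $B_{1/2}$.
\item In the critical case, if $M\le S$ on $B_r(x)$ and $rM(x)\ge2$, then $\int_{B_r(x)}f\ge cS^{-\alpha}$.
\item If $(u_j,v_j)$ are solutions with $M_j(0)=1$ and $M_j\le S$ on $B_{L_j}$, where $L_j\to\infty$, then a subsequence converges locally uniformly to a solution.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The lower bounds are immediate. They imply $\underline u^q\le C\underline v$ and $\underline v^p\le C\underline u$. Also $\underline v\le C$ by \eqref{eq:mass} and \eqref{eq:tail}. On $B_{3/4}$ we have $v\le C_S\eps^{2s}+C\eps^{-\lambda}\underline v$ for every $\eps\le1/4$, hence $v\le C_S\underline v^{2s/n}$ there. For $1/2\le r<r'\le3/4$, splitting the potentials at radius $r'$ gives
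\[
 \sup_{B_r}u\le C_{r,r'}\Bigl(\sup_{B_{r'}}v^p+\underline u\Bigr),\qquad
 \sup_{B_r}v\le C_{r,r'}\Bigl(\sup_{B_{r'}}u^q+\underline v\Bigr).
\]
Using an intermediate radius, we get $\sup_{B_r}v\le C_{r,r'}(\sup_{B_{r'}}v^{pq}+\underline v)$. As $pq>1$, finitely many applications give $v\le C_S\underline v$ on $B_{5/8}$. The first displayed inequality then bounds $u$.

(ii) We use the doubling argument of \cite{PQS2007}. Let $z$ maximize $(r-|z-x|)M(z)$. The ball $B_{1/M(z)}(z)$ lies in $B_r(x)$, and $M\le2M(z)$ on it. Rescale this ball to $B_1$. By (i), $\underline u\ge c$ or $\underline v\ge c$, and in both cases $\underline u\ge c$. Thus $\int_{B_{1/2}}f\ge c$. In the original variables this mass is at least $cM(z)^{-\alpha}$.

(iii) The potentials of $f_j1_{B_R}$ and $g_j1_{B_R}$ are equicontinuous for fixed $R$, and \eqref{eq:tail} makes the remainders uniformly small on compact sets. A limit thus satisfies the system. It is nonzero, hence positive.
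\end{proof}

\subsection{Potentials of radial functions}

Let $k(r,\sigma)$ be the mean of $K(re-\sigma\omega)$ over $\omega\in\Sph^{n-1}$, where $|e|=1$. It is symmetric in $r,\sigma$, and
\[
 k(r,\sigma)=r^{-\lambda}\Phi(\sigma/r)\quad(\sigma<r),\qquad\Phi(0)=1 .
\]
For a radial function $w$, let $\overline w(r)$ be its average over $B_r$.

\begin{lemma}\label{lem:radialpot}
Assume that the potentials below are finite.
\begin{enumerate}
\item If $s\le1$, then $\Phi$ is nondecreasing on $[0,1)$. Hence, for bounded radial $w\ge0$, the function $K*(w1_{B_\rho^c})$ is nondecreasing on $[0,\rho]$, and $r^\lambda K*(w1_{B_\rho})$ is nonincreasing on $[\rho,\infty)$.
\item If $w\ge0$ is bounded, radial, nonincreasing and nonzero, then $-(K*w)'\ge c_{w,R}\,r$ on $(0,R)$ in the sense of distributions, for every $R$.
\item For bounded radial $w\ge0$, the function $\overline{K*w}$ is a fixed positive multiple of the convolution of $|\cdot|^{-\lambda-2}$ with $\overline w$ in $\R^{n+2}$.
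\end{enumerate}
\end{lemma}

\begin{proof}
For $s\le1$ the kernel is subharmonic off the origin, which proves (i). Let $\hat k$ be the analogue of $k$ for $|\cdot|^{-\lambda-2}$ in $\R^{n+2}$. The divergence theorem and an integration by parts in the polar angle (a direct computation if $n=1$) give the classical formula
\[
 -\partial_\sigma(K*1_{B_r})(\sigma)
 =r^{n-1}\int_{\Sph^{n-1}}K(\sigma e-r\omega)\,e\cdot\omega\dd\omega
 =c\,r^n\sigma\,\hat k(r,\sigma),\qquad\sigma\ne r .
\]
Since $\hat k\ge(r+\sigma)^{-\lambda-2}$, the layer-cake formula gives (ii). Finally, Tonelli's theorem gives
\[
 \int_{B_r}K*w=\int w\,(K*1_{B_r})=c\,r^n\int_0^\infty\hat k(r,\sigma)\,\overline w(\sigma)\sigma^{n+1}\dd\sigma,
\]
which is (iii).
\end{proof}

\section{The source-layer defect}\label{sec:defect}

\subsection{Layer intervals and their attraction}

Let $\E_e$ and $\Pp_e$ refer to the uniform probability on $\Sph^{n-1}$. Given $e$, an \emph{$f$-interval} at level $t>0$ is a component $I$ of $\{f>t\}\cap(z+\R e)$, where $z\in e^\perp$. For $t<f(x)$, let $I(e,x,t)$ be the one containing $x$. Its endpoints are semicontinuous, hence measurable, functions of $(e,x,t)$. Define a measure $\mu_e$ on the $f$-intervals by summing over components and integrating in $\dd z\dd t$. Then
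\begin{equation}\label{eq:layercake}
 \int\!\!\int_I\varphi(x,I)\dd x\dd\mu_e(I)=\int_{\R^n}\int_0^{f(x)}\varphi(x,I(e,x,t))\dd t\dd x .
\end{equation}
Define $\nu_e$ on the $g$-intervals $J$ in the same way.

If $|I(e,x,t)|>\ell$, then $f>t$ on a segment of length $\ell/2$ issuing from $x$ in the direction $e$ or $-e$. Polar coordinates and \eqref{eq:mass} give
\begin{equation}\label{eq:long}
 \Pp_e\{|I(e,x,t)|>\ell\}\le Ct^{-1}\ell^{-q\alpha}\qquad(\ell>0).
\end{equation}
In particular, for almost every $e$ the unbounded intervals are null for $\mu_e$ and $\nu_e$. We consider only such directions and only bounded intervals. For $n\ge2$ we also discard the null set of pairs $I,J$ on a common line.

Let $x_\pm$ and $y_\pm$ be the endpoints of $I$ and $J$, ordered along $e$, and let $m_I,m_J$ be the $e$-coordinates of the midpoints. Note that $u(x_\pm)=t^{1/q}$. For $x\in I$ and $y\in J$ put
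\[
 K_I=\tfrac12\sum_\pm K(x_\pm-y),\qquad K_J=\tfrac12\sum_\pm K(x-y_\pm),\qquad D_e=\frac{((x-y)\cdot e)^2}{|x-y|^2}.
\]

\begin{lemma}[Interval identity]\label{lem:interval}
The number
\begin{equation}\label{eq:force}
 \cF(I,J)=\int_J[K(x_--y)-K(x_+-y)]\dd y=\int_I[K(x-y_+)-K(x-y_-)]\dd x
\end{equation}
is positive, zero or negative together with $m_I-m_J$, and
\begin{equation}\label{eq:interval}
 \int_{I\times J}(2K-K_I-K_J)+(m_I-m_J)\cF(I,J)=\lambda\int_{I\times J}D_eK .
\end{equation}
\end{lemma}

\begin{proof}
We recall the computation from \cite{OpenAI2026,MeiWei2026}. Write $K(x-y)=\mathcal K(h)=(\varrho^2+h^2)^{-\lambda/2}$, where $h=(x-y)\cdot e$ and $\varrho>0$ is the distance between the lines. Put $d=m_I-m_J$. Both integrals in \eqref{eq:force} equal $-\int_{I\times J}\mathcal K'$. Integrating by parts about the two midpoints gives
\[
 \int_{I\times J}(2K-K_I-K_J)=-\int_{I\times J}(h-d)\mathcal K'(h),
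\]
which is \eqref{eq:interval}. The variable $h$ has density $T(|h-d|)$, with $T$ nonincreasing. Hence
\[
 \cF(I,J)=\int_0^\infty|\mathcal K'(h)|\,[T(|h-d|)-T(|h+d|)]\dd h .
\]
For $d>0$ the bracket is nonnegative and has integral $2\int_0^dT>0$. The case $d\le0$ follows by symmetry. If $n=1$, then $\lambda<1$, and we let $\varrho\downarrow0$. The identities persist by dominated convergence and the strict sign by Fatou's lemma.
\end{proof}

For an open set $\Omega$ define the \emph{defect}
\[
 \cD(\Omega)=\E_e\iint_{\overline I\cup\overline J\subset\Omega}(m_I-m_J)\cF(I,J)\dd\mu_e(I)\dd\nu_e(J).
\]
The integrand is nonnegative. Thus, if no point lies in more than $l$ of the sets $\Omega_i\subset\Omega$, then $\sum_i\cD(\Omega_i)\le l\,\cD(\Omega)$. The defect scales like $\int_\Omega u^{q+1}$, so it is scale invariant in the critical case.

\begin{lemma}\label{lem:defect}
\begin{enumerate}
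\item If $\cD(\R^n)=0$, then $u,v$ are radial and decreasing about a common point.
\item If solutions $(u_j,v_j)$ converge locally uniformly to a solution $(u,v)$, then $\cD(\Omega)\le\liminf\cD_j(\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For almost every $e$ we have $m_I=m_J$ for almost every pair. So there is $c(e)$ with $m_I=c(e)$ and $m_J=c(e)$ almost everywhere. Disjoint intervals on one line cannot share a midpoint. By continuity, $f$ and $g$ are symmetric about the hyperplane $x\cdot e=c(e)$ and nonincreasing away from it. These directions are dense, so the superlevel sets of $f$ are convex. The recession cone of a nonempty one is invariant under all reflections, and it is not $\R^n$ by \eqref{eq:mass}. The set is therefore bounded, and its centroid lies on all the hyperplanes. This proves symmetry. Strict decrease follows from Lemma~\ref{lem:radialpot}(ii).

(ii) The restriction of $f$ to a line has at most countably many local minimum values. Let $t$ be any other level and $I$ a bounded component at that level. There are points with $f<t$ arbitrarily near each endpoint. Hence the components of $\{f_j>t\}$ through the midpoint of $I$ converge to $I$. Distinct intervals eventually have distinct approximants, and the same holds for $g$. The integrand is continuous in the endpoints, so Fatou's lemma applies.
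\end{proof}

\subsection{An upper bound for the defect}

Fix $0<\theta<\min\{1,\alpha,\beta\}$. Let $\eta(x)=\min\{1,(2-|x|)_+\}$ and $\dd\pi=f(x)g(y)K(x-y)\dd x\dd y$. The marginals of $\pi$ have densities $u^{q+1}$ and $v^{p+1}$.

\begin{proposition}\label{prop:upper}
Every solution satisfies
\begin{equation}\label{eq:upper}
 \frac12\Bigl(a+b-\frac\lambda n\Bigr)\int\eta\,(u^{q+1}+v^{p+1})+\cD(B_1)\le C\int_{B_2}M^{N-\theta}.
\end{equation}
\end{proposition}

\begin{proof}
Set $c_I=\inf_I\eta$, $c_J=\inf_J\eta$, $E_f=\int\eta fu$, $E_g=\int\eta gv$, and
\[
 X=\iint|\eta(x)-\eta(y)|\dd\pi,\qquad
 L_f=\E_e\int u(x)\int_0^{f(x)}\bigl(\eta(x)-c_{I(e,x,t)}\bigr)\dd t\dd x .
\]
Define $L_g$ similarly. Multiply \eqref{eq:interval} by $\min\{c_I,c_J\}$. Since $K_I,K_J\ge0$, we get
\begin{multline*}
 \int_{I\times J}[c_I(K-K_I)+c_J(K-K_J)]+\min\{c_I,c_J\}(m_I-m_J)\cF(I,J)\\
 \le\int_{I\times J}\bigl[\lambda\eta(x)D_e+|\eta(x)-\eta(y)|+(\eta(x)-c_I)+(\eta(y)-c_J)\bigr]K .
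\end{multline*}
Integrate against $\mu_e\otimes\nu_e$ and average in $e$. By \eqref{eq:layercake}, the terms $c_IK$ and $c_IK_I$ each have integral at most $E_f$, and the difference of these integrals is
\[
 \E_e\int\!\!\int_0^{f(x)}c_I\,(u(x)-t^{1/q})\dd t\dd x\ge aE_f-L_f .
\]
Here we used $\int_0^f(u-t^{1/q})\dd t=afu$. As $\E_eD_e=1/n$, we obtain
\[
 aE_f+bE_g+\cD(B_1)\le\frac\lambda nE_f+X+2L_f+2L_g .
\]
Moreover $|E_f-E_g|\le X$. It remains to bound $X$, $L_f$ and $L_g$.

We have $\eta(x)-c_I\le1_{B_2}(x)|I|^\theta$. Since $\theta<q\alpha$, \eqref{eq:long} gives $\E_e|I|^\theta\le Ct^{-\theta/(q\alpha)}$. Therefore
\[
 L_f\le C\int_{B_2}u^{q+1-\theta/\alpha}\le C\int_{B_2}M^{N-\theta},
\]
and similarly for $L_g$. Next, $|\eta(x)-\eta(y)|\le|x-y|^\theta(1_{B_2}(x)+1_{B_2}(y))$. By \eqref{eq:tail},
\[
 \int|x-y|^\theta K(x-y)g(y)\dd y\le r^\theta u(x)+Cr^{\theta-\alpha}\qquad(r>0).
\]
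The choice $r=u(x)^{-1/\alpha}$, and the analogous estimate for $f$, bound $X$ by the same integral.
\end{proof}

The next lemma is a form of Simon's absorption argument \cite{Simon1997}.

\begin{lemma}\label{lem:absorb}
Suppose that for every $\eps>0$ there is $C_\eps$ such that all solutions satisfy
\begin{equation}\label{eq:absorb}
 \int_{B_1}M^{N-\theta}\le\eps\int_{B_{10}}M^{N-\theta}+C_\eps .
\end{equation}
Then all solutions satisfy $\int_{B_2}M^{N-\theta}\le C$.
\end{lemma}

\begin{proof}
For a given solution, let $\Psi(x,r)=r^{N-\theta-n}\int_{B_r(x)}M^{N-\theta}$. Its supremum $\Psi_*$ over the balls with $B_{2r}(x)\subset B_4$ is finite by continuity. Cover such a ball $B_r(x)$ by $C$ balls $B_{r/20}(x_i)$ centered in it. The rescaled hypothesis gives $\Psi(x_i,r/20)\le C\eps\Psi(x_i,r/2)+C_\eps$, and $B_r(x_i)\subset B_4$. Hence $\Psi_*\le C\eps\Psi_*+CC_\eps$, and we take $\eps$ small.
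\end{proof}

This already recovers the known subcritical case of Theorem~\ref{thm:main}. If $a+b>\lambda/n$, then \eqref{eq:upper} and Young's inequality give \eqref{eq:absorb}. Hence $\int_{B_1}M^N\le C$ for all solutions. Rescaling yields $R^{N-n}\int_{B_R}M^N\le C$ for all $R$, which is impossible because $N>n$.

\subsection{Proof of Theorem~\ref{thm:symmetry}}

Fix $e$, and now let $c_I=\inf_I\eta(\cdot/R)$ and $c_J=\inf_J\eta(\cdot/R)$. Each $f$-interval is in equilibrium:
\[
 \int\cF(I,J)\dd\nu_e(J)=u(x_-)-u(x_+)=0,\qquad\int|\cF(I,J)|\dd\nu_e(J)\le2u(x_-).
\]
By the one-dimensional area formula, the intervals contained in $B_{2R}$ have $\mu_e$-measure at most $\int_{B_{2R}}|\nabla f|$. The same statements hold for $g$-intervals. Fubini's theorem therefore gives
\[
 \iint(c_I\tanh m_I-c_J\tanh m_J)\cF\dd\mu_e\dd\nu_e=0,
\]
and consequently
\begin{equation}\label{eq:balance}
 \iint\min\{c_I,c_J\}(\tanh m_I-\tanh m_J)\cF\dd\mu_e\dd\nu_e\le\iint|c_I-c_J|\,|\cF|\dd\mu_e\dd\nu_e .
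\end{equation}

Consider the pairs with $c_I>c_J$, for which $I\subset B_{2R}$. For $x\in I$, let $d_1\le d_2$ be the two distances $|x-y_\pm|$. The infimum defining $c_J$ is attained at an endpoint, so $c_I-c_J\le\min\{1,d_2/R\}$. Also $d_2(d_1^{-\lambda}-d_2^{-\lambda})\le C(d_2-d_1)d_1^{-\lambda}\le C|J|d_1^{-\lambda}$. Put $w=K*(f1_{B_{2R}})$. The second formula in \eqref{eq:force} gives
\[
 \int(c_I-c_J)_+|\cF|\dd\mu_e(I)\le\frac CR\min\{R,|J|\}\,(w(y_-)+w(y_+)).
\]
Let $y\in J$ be within distance $R$ of an endpoint $y_\pm$. If $y_\pm\in B_{4R}$, then $y\in B_{5R}$ and $w(y_\pm)\le v(y_\pm)\le v(y)$. Otherwise $w(y_\pm)\le Cw(y)$. The last display is thus at most $CR^{-1}\int_J(v1_{B_{5R}}+w)$. Integrate in $J$ and use $\int gw=\int_{B_{2R}}fu$. Treating the pairs with $c_J>c_I$ symmetrically, we bound the right side of \eqref{eq:balance} by
\[
 \frac CR\int_{B_{5R}}(u^{q+1}+v^{p+1}).
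\]
This tends to zero along a sequence $R\to\infty$. By Lemma~\ref{lem:interval} and monotone convergence, $m_I=m_J$ for almost every pair. Hence $\cD(\R^n)=0$, and Lemma~\ref{lem:defect}(i) finishes the proof.\qed

\section{A virial inequality on necks}\label{sec:neck}

From now on we assume \eqref{eq:critical}, so that \eqref{eq:crit-exp} holds.

\subsection{Interaction across an annulus}

\begin{lemma}[Neck inequality]\label{lem:neck}
There is $A=A(n,s,p,q)>1$ with the following property. For any solution, let $\Gamma=B_A\setminus B_1$, $v_1=K*(f1_{B_1})$ and $v_2=K*(f1_{B_A^c})$. Then
\begin{align}
 \int_{B_A^c}gv_1&\le C\int_\Gamma(u^{q+1}+v^{p+1}),\label{eq:neck1}\\
 \int_{\R^n}g\min\{v_1,v_2\}&\le C\int_\Gamma u^{q+1}.\label{eq:neck2}
\end{align}
The same inequalities hold with the two components interchanged.
\end{lemma}

\begin{proof}
For a smooth compactly supported vector field $Y$ we have the virial identity
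\[
 -\int fY\cdot\nabla u-\int gY\cdot\nabla v=\lambda\iint\frac{(Y(x)-Y(y))\cdot(x-y)}{|x-y|^2}\dd\pi ;
\]
compare \cite[Lemma 3.1]{MeiWei2026}. To prove it for any order, replace $K$ by $(|x|^2+\eps^2)^{-\lambda/2}$ in the two potentials and use Fubini's theorem. As $\eps\to0$ the potentials converge in $C^1_{\rm loc}$, because $f,g$ are smooth, and dominated convergence applies on the right.

Take $Y=x\chi$ and put $\zeta=-x\cdot\nabla\chi$. The left side equals $\int(n\chi-\zeta)(au^{q+1}+bv^{p+1})$. By \eqref{eq:crit-exp} the identity becomes
\begin{equation}\label{eq:virial}
 \iint(\chi(x)-\chi(y))\,H(x,y)\dd\pi=\int\zeta\,(au^{q+1}+bv^{p+1}),\qquad
 H=\alpha-\lambda\frac{x\cdot(x-y)}{|x-y|^2}.
\end{equation}
Fix $A_0>1$ such that $H\ge\alpha/2$ for $|y|\ge A_0|x|$ and $H\le-\beta/2$ for $|x|\ge A_0|y|$. Given $\eps>0$, for all large $A$ there is a smooth radial $\chi$ with $\chi=1$ on $B_{A_0}$, $\chi=0$ outside $B_{A/A_0}$, and $0\le\zeta\le\eps$.

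Write $Z=\beta+y\cdot\nabla_y$. Then $HK=-ZK$, so
\begin{equation}\label{eq:signs}
 -Zv_1\ge\tfrac\alpha2v_1\ \text{ where }\chi<1,\qquad Zv_2\ge\tfrac\beta2v_2\ \text{ where }\chi>0 .
\end{equation}
Let $v_0=v-v_1-v_2$ and $E_0=\int_\Gamma u^{q+1}=\int gv_0$. The integrand on the left of \eqref{eq:virial} is bounded for $x\in\Gamma$. Separating the regions $x\in B_1$, $x\in\Gamma$ and $x\notin B_A$ gives
\begin{equation}\label{eq:split}
 \int v^p\bigl[(1-\chi)(-Zv_1)+\chi Zv_2\bigr]\le b\int\zeta v^{p+1}+C_AE_0 .
\end{equation}
Together with \eqref{eq:signs}, this proves \eqref{eq:neck1}.

Next, $v_i^pZv_i=b\operatorname{div}(yv_i^{p+1})$, and $v_1=O(|y|^{-\lambda})$ with $\lambda(p+1)>n$. Hence
\[
 \int(1-\chi)v_1^p(-Zv_1)=b\int\zeta v_1^{p+1},\qquad\int\chi v_2^pZv_2=b\int\zeta v_2^{p+1}.
\]
Subtracting these identities from \eqref{eq:split} and using \eqref{eq:signs}, we find
\[
 c\int\bigl[(1-\chi)(v^p-v_1^p)v_1+\chi(v^p-v_2^p)v_2\bigr]\le b\int\zeta\,(v^{p+1}-v_1^{p+1}-v_2^{p+1})+C_AE_0 .
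\]
Put $m=\min\{v_1,v_2\}$. For $i=1,2$ we have $(v^p-v_i^p)v_i\ge cv^{p-1}(v-v_i)v_i\ge cv^pm$. On the other side,
\[
 b\bigl(v^{p+1}-\max\{v_1,v_2\}^{p+1}\bigr)\le v^p(m+v_0).
\]
Thus $c\int gm\le\eps\int gm+C_AE_0$, with $c$ independent of $\eps$ and $A$. Since $\int gm\le\int_{B_1}fu<\infty$, the choice $\eps=c/2$ proves \eqref{eq:neck2}. The argument works for every large $A$, so one value serves for both components.
\end{proof}

\subsection{Decay along a neck}

By symmetry we assume from now on that $p\le q$. Then $q>1$ and $\alpha\le\beta$. Put $\kappa=(p+1)\alpha$. For $\rho>0$ define the scale-invariant quantities
\begin{align*}
 \sU_-&=\rho^{-\beta}\int_{B_\rho}g,&\sU_+&=\rho^\alpha\int_{B_\rho^c}|y|^{-\lambda}g,&\sU&=\sU_-+\sU_+,\\
 \sV_-&=\rho^{-\alpha}\int_{B_\rho}f,&\sV_+&=\rho^\beta\int_{B_\rho^c}|y|^{-\lambda}f,&\sV&=\sV_-+\sV_+,
\end{align*}
and let $\sW=\sU^{q+1}+\sV^{p+1}$. The surface terms cancel on differentiation, so
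\begin{equation}\label{eq:derivs}
 \rho\,\sU'=-\beta\sU_-+\alpha\sU_+,\qquad\rho\,\sV'=-\alpha\sV_-+\beta\sV_+ .
\end{equation}
Call $\rho$ an \emph{$S$-neck radius} if $|x|M(x)\le S$ for $\rho/2\le|x|\le2A\rho$. At such a radius, Lemma~\ref{lem:local}(i) on the balls $B_{\rho/2}(x)$ gives
\begin{equation}\label{eq:harnack}
 c\,\sU\le\rho^\alpha u(x)\le C_S\sU,\qquad c\,\sV\le\rho^\beta v(x)\le C_S\sV\qquad(\rho\le|x|\le A\rho).
\end{equation}

\begin{proposition}\label{prop:decay}
For every $S$ there is $\eps_S>0$ such that the following holds. Suppose that every $\rho\in[\rho_0,\rho_1]$ is an $S$-neck radius, that $\sW(\rho_0)<\eps_S$, and that $\sW'(\rho_0)<0$. Then, on $[\rho_0,\rho_1]$,
\[
 \sW\le C_S(\rho/\rho_0)^{-\kappa},\qquad\min\{\sV_-,\sV_+\}\le C_S\sW^{1-a}.
\]
\end{proposition}

\begin{proof}
Constants here depend on $S$. Consider an $S$-neck radius and rescale it to $1$. By \eqref{eq:harnack},
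\[
 v_1(y)\ge\sV_-(1+|y|)^{-\lambda},\qquad v_2(y)\ge v_2(0)(1+|y|)^{-\lambda},\qquad v_2(0)\ge\sV_+-C\sU^q .
\]
Since $\int(1+|y|)^{-\lambda}g\ge c\,\sU$, inequality \eqref{eq:neck2} gives $\min\{\sV_-,\sV_+\}\le C\sU^q$. This proves the second assertion. Similarly, \eqref{eq:neck1} gives $\sV_-(\sU_+-C\sV^p)\le C\sW$, so $\sV_-\sU_+\le C\sW$. The same estimates hold with the components interchanged.

Put $z_\pm=\sU_\pm\sW^{-a}+\sV_\pm\sW^{-b}$. The four estimates bound the four terms of the product $z_-z_+$, and give
\[
 z_-z_+\le C\sW^{1-a-b}=C\sW^{2s/n}.
\]
By \eqref{eq:derivs} and $(q+1)\beta\ge\kappa$,
\[
 n-Cz_-\le\rho\,\sW'/\sW\le-\kappa+Cz_+ .
\]
At each $S$-neck radius we therefore have
\[
 \text{either}\quad\rho\,\sW'/\sW\le-\kappa+C\sW^{s/n}\qquad\text{or}\quad\rho\,\sW'/\sW\ge n-C\sW^{s/n}.
\]
Choose $\eps_S$ with $C\eps_S^{s/n}\le\frac12\min\{\kappa,n\}$. Then $\sW'$ cannot vanish while $\sW\le\eps_S$. By continuity the first alternative holds throughout $[\rho_0,\rho_1]$. It gives first $\sW\le\eps_S(\rho/\rho_0)^{-\kappa/2}$, so that $\int_{\rho_0}^{\rho_1}\sW^{s/n}\dd\rho/\rho\le C$. A second integration gives the stated rate.
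\end{proof}

\section{Radial solutions have finite energy}\label{sec:radial}

\begin{proposition}\label{prop:radial}
If a solution is radial and decreasing about the origin, then $\sW(\rho)=O(\rho^{-\kappa})$ as $\rho\to\infty$. In particular $v=O(r^{-\lambda})$ and $M^n=O(r^{-n-\kappa})$.
\end{proposition}

The proof needs information on the share of $v$ that is generated inside a ball. For $s\ge1$ this share is monotone, by the first lemma below. For $s<1$ the second lemma provides a substitute.

\subsection{Two comparison lemmas}

For bounded, radial, nonincreasing, nonzero functions $w_1,w_2\ge0$, write $w_1\succ w_2$ if $\overline w_1/\overline w_2$ is nonincreasing. Let $I_\gamma w=|\cdot|^{\gamma-n}*w$.

\begin{lemma}[Concentration order]\label{lem:order}
Let $0<\gamma<n$ and $w_1\succ w_2$, with $I_\gamma w_i$ finite.
\begin{enumerate}
\item We have $I_\gamma w_1\succ I_\gamma w_2$. If $w_1,w_2$ are not proportional, then $(\overline{I_\gamma w_1}/\overline{I_\gamma w_2})'\le-c_Rr$ on $(0,R)$ for every $R$.
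\item If $\gamma\ge2$, then $I_\gamma w_1/I_\gamma w_2$ is nonincreasing.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By the composition formula for Riesz potentials we may assume $\gamma\le2$. By Lemma~\ref{lem:radialpot}(iii), $W=\overline{I_\gamma w_2}$ is, up to a constant, the potential of order $\gamma$ of $\overline w_2$ in $\R^{n+2}$. Let $W_\rho$ be the part generated by $\overline w_21_{[0,\rho]}$. Write $\overline w_1/\overline w_2=c_0+\int1_{[0,\rho]}\dd m(\rho)$ with a nonnegative measure $m$ on $(0,\infty)$. Then
\[
 \overline{I_\gamma w_1}/W=c_0+\int(W_\rho/W)\dd m(\rho).
\]
Apply Lemma~\ref{lem:radialpot}(i) in $\R^{n+2}$. On $(0,\rho]$ the function $W-W_\rho$ is positive and nondecreasing, while $W'=n(I_\gamma w_2-W)/r\le-c_\rho r$ by Lemma~\ref{lem:radialpot}(ii). On $[\rho,\infty)$ the function $r^nW_\rho$ is positive and nonincreasing, since $n\le n+2-\gamma$, while $(r^nW)'>0$. Hence $(W_\rho/W)'\le-c_{\rho,R}\,r$ on $(0,R)$ in the sense of distributions. Integrating against $m$ proves both assertions.

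(ii) By (i) and composition it suffices to treat $\gamma=2$. Then $I_2w(r)=c\int_r^\infty\sigma\overline w(\sigma)\dd\sigma$, and monotonicity of a ratio passes to the ratio of the tail integrals.
\end{proof}

\begin{lemma}\label{lem:shell}
Let $s<1$. Let $w$ be radial, zero in $B_1$, with $\sigma^{-n}\le w(\sigma)\le1$ for $\sigma\ge1$, and with finite potential. Then $r^\lambda K*w(r)\ge K*w(1)$ for $r\ge1$.
\end{lemma}

\begin{proof}
Put $m(\sigma)=\sigma^nw(\sigma)\in[1,\sigma^n]$. The difference of the two sides is a positive multiple of
\[
 \int_1^\infty m(\sigma)\,[k(1,\sigma/r)-k(1,\sigma)]\frac{\dd\sigma}\sigma .
\]
With $1$ in place of $m$, this integral equals $\int_1^r\Phi(1/\sigma)\dd\sigma/\sigma$. The bracket is nonnegative for $\sigma>r$, and $k(1,\sigma/r)\ge1$ for $\sigma<r$. The integral is therefore at least
\[
 \int_1^r\bigl[\Phi(1/\sigma)-(\sigma^n-1)(k(1,\sigma)-1)_+\bigr]\frac{\dd\sigma}\sigma .
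\]
Let $t=1/\sigma$. The spherical mean of $|e-t\omega|^{-n}$ is $(1-t^2)^{-1}$, by the Poisson formula. Jensen's inequality gives $\Phi(t)\le(1-t^2)^{-1}$. Since $t^\lambda-t^n\le1-t^{2s}\le1-t^2$, we obtain
\[
 k(1,\sigma)-1=t^\lambda\Phi(t)-1\le t^n\Phi(t).
\]
The last integrand is thus nonnegative.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:radial}}

Monotonicity and \eqref{eq:mass} give $rM(r)\le S$ for some $S$. So every radius is an $S$-neck radius. If $\liminf_{\rho\to\infty}\sW=0$, there is $\rho_0$ with $\sW(\rho_0)<\eps_S$ and $\sW'(\rho_0)<0$. Proposition~\ref{prop:decay} and \eqref{eq:harnack} then give all the assertions.

Suppose instead that $\liminf\sW>0$. Put $P=r^nu^{q+1}$ and $Q=r^nv^{p+1}$. We have $\sU\ge c\sV^p$ and $\sV\ge c\,\sU^q$. By \eqref{eq:harnack}, the lower limits $P_\infty,Q_\infty$ of $P,Q$ at infinity are therefore positive and finite. We shall prove
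\begin{equation}\label{eq:liminf}
 aP_\infty\ge(1-b)Q_\infty .
\end{equation}
The proof does not use $p\le q$, so it also gives $bQ_\infty\ge(1-a)P_\infty$. Multiplying the two inequalities gives $a+b\ge1$, a contradiction.

Since $g$ is decreasing, $\int_{B_R}|y\cdot\nabla g|\le n\int_{B_R}g$. So $|y\cdot\nabla g|$ has a finite continuous potential, and differentiation of the scaling relation gives
\[
 \alpha u+x\cdot\nabla u=K*(p\beta g+y\cdot\nabla g).
\]
Fix $\rho$, and let $v_1=K*(f1_{B_\rho})$, $v_2=v-v_1$ and $\omega_\rho=v_1/v$. Multiply the last identity by $f1_{B_\rho}$ and integrate. In polar coordinates the result is the absolutely convergent formula
\[
 aP(\rho)=(1-b)\int_0^\infty\omega_\rho Q'\dd r .
\]
As $Q(0)=0$, the area formula turns this into
\begin{equation}\label{eq:radial-layers}
 aP(\rho)=(1-b)\int_0^\infty\sum_{(r_-,r_+)}[\omega_\rho(r_-)-\omega_\rho(r_+)]\dd\tau .
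\end{equation}
The sum runs over the components of $\{Q>\tau\}$, with the convention $\omega_\rho(\infty)=0$.

We claim that every summand is nonnegative, provided that
\begin{equation}\label{eq:goodrho}
 \sigma^nf(\sigma)\ge\rho^nf(\rho)\qquad\text{for all }\sigma\ge\rho .
\end{equation}
If $s\ge1$, then $\omega_\rho$ is nonincreasing by Lemma~\ref{lem:order}(ii), because $f1_{B_\rho}\succ f$. Let $s<1$ and $r_+<\infty$. We use Lemma~\ref{lem:radialpot}(i) in three cases.
\begin{itemize}
\item On $[0,\rho]$ the function $v_2$ is nondecreasing and $v$ is decreasing, so $\omega_\rho$ is nonincreasing. This settles the case $r_+\le\rho$.
\item On $[\rho,\infty)$ the function $r^\lambda v_1$ is nonincreasing, and hence so is $r^\beta v_1$. Since $\omega_\rho=r^\beta v_1/Q^b$ and $Q(r_-)=Q(r_+)$, this settles the case $r_-\ge\rho$.
\item If $r_-<\rho<r_+$, then \eqref{eq:goodrho} and the rescaled Lemma~\ref{lem:shell} give $r_+^\lambda v_2(r_+)\ge\rho^\lambda v_2(\rho)$. The opposite inequality holds for $v_1$. Hence $\omega_\rho(r_+)\le\omega_\rho(\rho)\le\omega_\rho(r_-)$.
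\end{itemize}

Choose $r_j\to\infty$ with $P(r_j)\to P_\infty$. The function $r^nf=r^\alpha P^{1-a}$ tends to infinity, so it has a minimum point $\rho_j$ on $[r_j,\infty)$. Then $\rho_j$ satisfies \eqref{eq:goodrho}, and $P(\rho_j)\le P(r_j)$. For $\tau<Q_\infty$, the set $\{Q>\tau\}$ has an unbounded component $(r_-,\infty)$, and $\omega_{\rho_j}(r_-)\to1$. Keep only this component in \eqref{eq:radial-layers} and apply Fatou's lemma. This proves \eqref{eq:liminf}.\qed

\section{Counting concentration points}\label{sec:count}

\subsection{Concentration with small defect}

\begin{lemma}[Isolation]\label{lem:isolation}
Let $(u_j,v_j)$ be solutions with $\cD_j(B_1)\to0$ and $M_j(0)\to\infty$. Then
\[
 M_j(0)^\alpha\int_{|y|>1}|y|^{-\lambda}f_j\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. Let $z_j$ maximize $(1-|z|)^{\lambda/\alpha}M_j(z)$ on $\overline B_1$. Put $d_j=1-|z_j|$ and $\delta_j=1/M_j(z_j)$. Then
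\begin{equation}\label{eq:selection}
 \delta_j^\alpha d_j^{-\lambda}\le M_j(0)^{-\alpha},\qquad L_j:=\frac{d_j}{4\delta_j}\to\infty .
\end{equation}
Rescale about $z_j$ by the factor $\delta_j$, keeping the same notation. Now $M_j(0)=1$ and $M_j\le S:=2^{\lambda/\alpha}$ on $B_{2L_j}$, and the defect of this ball tends to zero. By Lemmas~\ref{lem:local}(iii) and~\ref{lem:defect}, a subsequence converges to a solution that is radial and decreasing about some point. Translate this point to the origin. For large $j$ we still have $M_j\le S$ on $B_{L_j}$.

By Proposition~\ref{prop:radial}, there is $\rho_0$ such that the limit satisfies $|x|M<1$ for $|x|\ge\rho_0/2$, together with $\sW(\rho_0)<\eps_4$ and $\sW'(\rho_0)<0$. By \eqref{eq:tail} and \eqref{eq:derivs}, the last two inequalities hold for $\sW_j$ when $j$ is large. Let $R_j\le L_j/2$ be the largest number such that $|x|M_j\le4$ for $\rho_0/2\le|x|\le R_j$. Then $R_j\to\infty$. At $\rho_j=R_j/(2A)$, Proposition~\ref{prop:decay} gives
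\[
 \min\{\sV_{j,-},\sV_{j,+}\}\le C\rho_j^{-\kappa(1-a)}=o(\rho_j^{-\alpha}),
\]
with $C$ independent of $j$, because $\kappa(1-a)=\alpha(1-a)/b>\alpha$. On the other hand, $\rho_j^\alpha\sV_{j,-}\ge\int_{B_1}f_j$ stays away from zero. The minimum is therefore $\sV_{j,+}$, and
\begin{equation}\label{eq:outer-small}
 \rho_j^\lambda\int_{|y|>\rho_j}|y|^{-\lambda}f_j\longrightarrow0 .
\end{equation}

If $R_j<L_j/2$, there is $x$ with $|x|=R_j$ and $R_jM_j(x)=4$. Lemma~\ref{lem:local}(ii) then gives $\int_{B_{R_j/2}(x)}f_j\ge cS^{-\alpha}$. For large $j$ this contradicts \eqref{eq:outer-small}. Hence $\rho_j=L_j/(4A)$. In the original variables, \eqref{eq:outer-small} implies
\[
 \int_{|y|>1}|y|^{-\lambda}f_j=o(\delta_j^{-\beta}L_j^{-\lambda})=o(\delta_j^\alpha d_j^{-\lambda}),
\]
and \eqref{eq:selection} completes the proof.
\end{proof}

\begin{lemma}[Two concentration points]\label{lem:two}
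There are $\Lambda\ge2$ and $c_0>0$ such that, for every solution,
\[
 |x-y|\min\{M(x),M(y)\}\ge\Lambda\quad\Longrightarrow\quad\cD(B_{2|x-y|}(x))\ge c_0 .
\]
\end{lemma}

\begin{proof}
Otherwise, after rescaling and rigid motions, there are fixed points with $|x-y|=1$ and solutions with $M_j(x),M_j(y)\to\infty$ and $\cD_j(B_2(x))\to0$. Let $S_j$ be the maximum of $M_j$ on $\overline B_{1/4}(x)\cup\overline B_{1/4}(y)$, attained at $z_j$. Lemma~\ref{lem:isolation}, applied on $B_{1/4}(z_j)\subset B_2(x)$, shows that the integral of $f_j$ over the one of these two balls not containing $z_j$ is $o(S_j^{-\alpha})$. By Lemma~\ref{lem:local}(ii) that integral is at least $cS_j^{-\alpha}$, a contradiction.
\end{proof}

\subsection{Logarithmic energy growth}

\begin{proposition}\label{prop:symmetric}
Every solution is radial and decreasing about some point.
\end{proposition}

\begin{proof}
\emph{Step 1: a distribution estimate.} We claim that every solution satisfies
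\begin{equation}\label{eq:distribution}
 |\{M>\tau\}\cap B_1|\le C\tau^{-n}\bigl(1+\cD(B_5)\log\tau\bigr)\qquad(\tau\ge\Lambda).
\end{equation}
Let $x_1,\dots,x_l$ be a maximal $\Lambda/\tau$-separated subset of the set on the left. That set has measure at most $Cl\tau^{-n}$, so we may assume $l\ge2$. Let $d_i\in[\Lambda/\tau,2]$ be the distance from $x_i$ to the nearest other chosen point. By Lemma~\ref{lem:two}, each ball $B_{2d_i}(x_i)\subset B_5$ has defect at least $c_0$. The balls $B_{d_i/2}(x_i)$ are disjoint. A given point therefore lies in at most $C$ of the larger balls for each dyadic range of $d_i$, and in at most $C\log\tau$ of them in total. Hence $lc_0\le C\cD(B_5)\log\tau$, which proves the claim.

\emph{Step 2: the total defect is finite.} Integrate \eqref{eq:distribution} against $\tau^{n-\theta-1}\dd\tau$ over $\tau\ge T$, with $T$ large. For every $\eps>0$ we obtain
\[
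 \int_{B_1}M^{n-\theta}\le\eps\,\cD(B_5)+C_\eps .
\]
By Proposition~\ref{prop:upper}, $\cD(B_5)\le C\int_{B_{10}}M^{n-\theta}$. Thus Lemma~\ref{lem:absorb} applies, and \eqref{eq:upper} gives $\cD(B_1)\le C$ for all solutions. By scale invariance, $\cD(\R^n)\le C$.

\emph{Step 3: each solution is bounded.} Suppose that $|x_j|\to\infty$ and $M(x_j)\ge1$. Put $R_j=|x_j|/2$. By Step 2 and dominated convergence, $\cD(B_{R_j}(x_j))\to0$. Rescaling these balls to $B_1$ and applying Lemma~\ref{lem:isolation}, we get
\[
 M(x_j)^\alpha R_j^\lambda\int_{|y-x_j|>R_j}K(x_j-y)f(y)\dd y\longrightarrow0 .
\]
But the left side is at least $c\int_{B_1}f>0$. So $M$ is bounded.

\emph{Step 4: conclusion.} Apply \eqref{eq:distribution} and Step 2 to the solution rescaled by $R$. For large $R$,
\[
 \int_{B_R}M^n\le C+C\int_\Lambda^{R\sup M}\frac{\log\tau}\tau\dd\tau=O(\log^2R).
\]
Theorem~\ref{thm:symmetry} now applies.
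\end{proof}

\section{Identification of the profile}\label{sec:unique}

Let $(u_2,v_2)$ be any solution, translated so that it is radial about the origin. Let $(u_1,v_1)$ be a rescaling of the ground state. We compare them by sliding in the scale parameter, in the spirit of \cite{BerestyckiNirenberg1991}.

\subsection{Asymptotics and sliding}

Set $\varpi(r)=r^{-\lambda}$, $r^{-\lambda}\log r$ or $r^{2s-p\lambda}$, according as $p\lambda>n$, $p\lambda=n$ or $p\lambda<n$. By Proposition~\ref{prop:radial}, $v_i=O(r^{-\lambda})$, and hence $u_i=O(\varpi)$. We have $q\lambda>n$ and $q(p\lambda-2s)=q\kappa>n$. So $f_i=O(r^{-n-\eps})$ for some $\eps>0$. Inserting this in the two equations in turn gives the familiar asymptotics (compare \cite{HulshofVanderVorst1996,LeiLi2013})
\begin{equation}\label{eq:asymp}
 r^\lambda v_i\to\int f_i,\qquad
 \frac{u_i}{\varpi}\to
 \begin{cases}\int g_i,&p\lambda>n,\\ c_{n,s,p}\lim r^{p\lambda}g_i,&p\lambda\le n.\end{cases}
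\end{equation}

For positive continuous $w$, put $\cc[w]=\overline w/w$. Since
\begin{equation}\label{eq:logder}
 \bigl(\log(\overline w_1/\overline w_2)\bigr)'=\frac nr\Bigl(\frac1{\cc[w_1]}-\frac1{\cc[w_2]}\Bigr),
\end{equation}
the relation $w_1\succ w_2$ means $\cc[w_1]\ge\cc[w_2]$. Let $w_i$ stand for one of $f_i$, $u_i^{q+1}$, $v_i^{p+1}$. By Lemma~\ref{lem:radialpot}(ii) and \eqref{eq:asymp}, $\cc[w_i]>1$ on $(0,\infty)$, and
\begin{equation}\label{eq:ends}
 \cc[w_i]-1\sim A_ir^2\quad(r\to0),\qquad\cc[w_i]\sim A_i'r^\gamma(\log r)^{-l}\quad(r\to\infty).
\end{equation}
Here $A_i,A_i'>0$, and the exponents $\gamma>0$, $l\ge0$ do not depend on $i$. Say that $w_1\succ w_2$ \emph{strictly} if $\cc[w_1]>\cc[w_2]$ on $(0,\infty)$, $A_1>A_2$, and $A_1'>A_2'$.

Rescaling the first solution by $T$ replaces $\cc[w_1](r)$ by $\cc[w_1](Tr)$. By \eqref{eq:ends}, the relation $w_1\succ w_2$ holds for large $T$ and fails for small $T$. It is closed in $T$, and the strict relation is open in $T$.

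\begin{proposition}[Strong comparison]\label{prop:strong}
Suppose that $(u_1,v_1)\ne(u_2,v_2)$.
\begin{enumerate}
\item If $s>1$ and $f_1\succ f_2$, then this relation is strict.
\item If $s\le1$, $u_1^{q+1}\succ u_2^{q+1}$ and $v_1^{p+1}\succ v_2^{p+1}$, then both relations are strict.
\end{enumerate}
\end{proposition}

Since $pq\ne1$, no component of one solution is proportional to the corresponding component of a different solution. We use this in both parts.

\subsection{Proof of the strong comparison for \texorpdfstring{$s>1$}{s>1}}

By Lemma~\ref{lem:order}(ii), $v_1/v_2$ is nonincreasing. So is $g_1/g_2$, and hence $g_1\succ g_2$. By Lemma~\ref{lem:order}(i) and \eqref{eq:logder}, the ratio $\psi=\overline u_1/\overline u_2$ is strictly decreasing, and $\cc[u_1]-\cc[u_2]\ge c_Rr^2$ on $(0,R)$.

Fix $r$ and put $\ell=u_1(r)/u_2(r)\le\psi(r)$. For $\sigma\le r$,
\[
 h(\sigma):=\int_{B_\sigma}(u_1-\ell u_2)=(\psi(\sigma)-\ell)\int_{B_\sigma}u_2\ge0 .
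\]
Convexity and integration by parts give
\[
 \int_{B_r}(f_1-\ell^qf_2)\ge q\ell^{q-1}\Bigl[u_2(r)^{q-1}h(r)+\int_0^rh\,(-u_2^{q-1})'\dd\sigma\Bigr].
\]
The first term in the bracket yields $\cc[f_1]-\cc[f_2]\ge q(\cc[u_1]-\cc[u_2])$. This proves strictness on $(0,\infty)$ and at zero. For $r\ge2$ the second term is at least a positive constant, because $\psi(\sigma)-\ell\ge\psi(1)-\psi(2)$ when $\sigma\le1$. Since $\ell\le\psi(0+)$ and $f_2$ is integrable,
\[
 \frac{\cc[f_1](r)}{\cc[f_2](r)}=\frac{\int_{B_r}f_1}{\ell^q\int_{B_r}f_2}\ge1+c\qquad(r\ge2).
\]
This is strictness at infinity.\qed

\subsection{Proof of the strong comparison for \texorpdfstring{$s\le1$}{s<=1}}

Here we use that $(f_1,g_1)$ maximizes \eqref{eq:HLS}. For $0<\rho\le\infty$ normalize
\[
 F_i=f_i/\|f_i\|_{L^{1+1/q}(B_\rho)},\qquad G_i=g_i/\|g_i\|_{L^{1+1/p}(B_\rho)} .
\]
The hypothesis $v_1^{p+1}\succ v_2^{p+1}$ has three consequences. At any fixed point, $G_1/G_2$ is a nondecreasing function of $\rho$. Outside $B_\rho$ we have $G_1\le G_2$. Finally, $G_1^{1+1/p}-G_2^{1+1/p}$ has nonpositive integral over every shell $B_\rho\setminus B_r$. By concavity,
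\[
 G_1-G_2\le\tfrac p{p+1}G_2^{-1/p}\bigl(G_1^{1+1/p}-G_2^{1+1/p}\bigr),
\]
with strict inequality where $G_1\ne G_2$. As $G_2^{-1/p}$ is increasing, the layer-cake formula gives
\begin{equation}\label{eq:major}
 \int_{B_\rho}h\,(G_1-G_2)\le0
\end{equation}
for every radial nondecreasing $h\ge0$ with $hG_2\in L^1(B_\rho)$. The integrals converge because $G_1/G_2$ is bounded. The inequality is strict if $\rho=\infty$ and $h=1$. The same statements hold for $F_1,F_2$.

\emph{Strictness at infinity.} Take $\rho=\infty$ and put $\cB_i=\cB(F_i,G_i)$. Then $\cB_1\ge\cB_2$, and the system reads
\[
 K*F_i=\cB_iG_i^{1/p},\qquad K*G_i=\cB_iF_i^{1/q}.
\]
By \eqref{eq:major}, $\int F_1<\int F_2$, and also $\int G_1<\int G_2$ if $p\lambda>n$. The two limits in \eqref{eq:asymp} now give in turn
\begin{equation}\label{eq:strict-infty}
 \lim_{r\to\infty}G_1/G_2<1,\qquad\lim_{r\to\infty}F_1/F_2<1 .
\end{equation}
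These say that $A_1'>A_2'$ for both energy densities.

\emph{Strictness at finite radii and at zero.} Let $\rho<\infty$, and let the superscripts ``in'' and ``out'' denote restriction to $B_\rho$ and its complement. The glued functions
\[
 F^\sharp=F_2^{\rm in}+F_1^{\rm out},\qquad G^\sharp=G_2^{\rm in}+G_1^{\rm out}
\]
have the same norms as $F_1,G_1$. Hence $\cB(F_1,G_1)\ge\cB(F^\sharp,G^\sharp)$. By Lemma~\ref{lem:radialpot}(i), we may use $h=K*F_1^{\rm out}$ and $h=k(\rho,\cdot)$ in \eqref{eq:major}. This gives
\[
 \cB(F_1^{\rm out},G_1)\le\cB(F_1^{\rm out},G^\sharp),\qquad K*G_1(\rho)\le K*G^\sharp(\rho).
\]
In particular $\cB(F_1^{\rm in},G_1)\ge\cB(F_2^{\rm in},G^\sharp)$. Define
\[
 Q_i=\frac{\cB(F_i^{\rm in},G_i)}{K*G_i(\rho)}=\frac1{u_i(\rho)}\int_{B_\rho}F_iu_i
 =\bigl(|B_\rho|\,\cc[u_i^{q+1}](\rho)\bigr)^a .
\]
Let $m=\int_{B_\rho}F_2$. Then $m<Q_2$, and $1-m/Q_2\ge c\rho^2$ for small $\rho$, by Lemma~\ref{lem:radialpot}(ii).

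The function $\Delta=G_2-G^\sharp$ is nonnegative and vanishes in $B_\rho$. By Lemma~\ref{lem:radialpot}(i), $\cB(F_2^{\rm in},\Delta)\le m\,K*\Delta(\rho)$. With $\tau=K*\Delta(\rho)/K*G_2(\rho)\in[0,1)$, we conclude that
\[
 Q_1\ge\frac{\cB(F_2^{\rm in},G^\sharp)}{K*G^\sharp(\rho)}\ge\frac{Q_2-m\tau}{1-\tau}\ge Q_2+(Q_2-m)\tau .
\]
By \eqref{eq:strict-infty} and the monotonicity of $G_1/G_2$ in $\rho$, there are $c,R_0>0$, independent of $\rho$, with $\Delta\ge cG_2$ for $|y|>\max\{\rho,R_0\}$. Thus $\tau\ge c_R>0$ for $\rho\le R$. It follows that $Q_1>Q_2$ for every $\rho$, and that $Q_1/Q_2\ge1+c\rho^2$ near zero. So $u_1^{q+1}\succ u_2^{q+1}$ strictly. Interchanging the components in this last step gives the other relation.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

Strict inequality in \eqref{eq:closed} was excluded after Lemma~\ref{lem:absorb}. In the critical case, Proposition~\ref{prop:symmetric} allows us to take a translate of the given solution as $(u_2,v_2)$. Let $T>0$ be the smallest scale at which the rescaled ground state $(u_1,v_1)$ satisfies the order hypothesis in the relevant part of Proposition~\ref{prop:strong}. If the two solutions differed, the order would be strict and would persist for slightly smaller $T$. Hence they coincide.\qed

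\section{Further remarks}

\begin{remark}[Above the hyperbola]
Suppose that $u\le C|x|^{-\alpha}$ and $v\le C|x|^{-\beta}$, so that $M^N\le C|x|^{-N}$. Theorem~\ref{thm:symmetry} gives radial symmetry whenever $N>n-1$, that is, whenever
\[
 \frac{n-1}{p+1}+\frac{n-1}{q+1}>n-1-2s .
\]
For the supercritical scalar equation $-\Delta u=u^p$ this is a theorem of Zou \cite{Zou1995}.
\end{remark}

\begin{remark}[Higher-order differential systems]
For $s>1$ we have worked only with \eqref{eq:system}. The theorem transfers to the differential system in any class of solutions for which the potential representation is known; see \cite{HuLongZou2026} for a discussion of such representations.
\end{remark}

\begin{remark}[Unequal orders]
If the two equations have different orders, the force of $J$ on $I$ no longer balances that of $I$ on $J$, and the virial identity \eqref{eq:virial} is lost as well. Our argument gives no information in that case.
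\end{remark}

\section*{Acknowledgments}
This paper rests on the interval method of \cite{OpenAI2026}, on its Riesz-kernel form in \cite{MeiWei2026}, and on the symmetry defect introduced for the Newton kernel in \cite{GHPY2026}.

\begin{thebibliography}{99}

\bibitem{BerestyckiNirenberg1991}
H. Berestycki and L. Nirenberg,
On the method of moving planes and the sliding method,
\emph{Bol. Soc. Brasil. Mat.} \textbf{22} (1991), 1--37.

\bibitem{Brock1995}
F. Brock,
Continuous Steiner-symmetrization,
\emph{Math. Nachr.} \textbf{172} (1995), 25--48.

\bibitem{CGS1989}
L. Caffarelli, B. Gidas, and J. Spruck,
Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth,
\emph{Comm. Pure Appl. Math.} \textbf{42} (1989), 271--297.

\bibitem{CHVY2019}
J. A. Carrillo, S. Hittmeir, B. Volzone, and Y. Yao,
Nonlinear aggregation-diffusion equations: radial symmetry and long time asymptotics,
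\emph{Invent. Math.} \textbf{218} (2019), 889--977.

\bibitem{ChenLiOu2005}
W. Chen, C. Li, and B. Ou,
Classification of solutions for a system of integral equations,
\emph{Comm. Partial Differential Equations} \textbf{30} (2005), 59--65.

\bibitem{ChenLiOu2006}
W. Chen, C. Li, and B. Ou,
Classification of solutions for an integral equation,
\emph{Comm. Pure Appl. Math.} \textbf{59} (2006), 330--343.

\bibitem{GHPY2026}
Y. Guo, Y. Hu, S. Peng, and T. Yuan,
Classification of positive solutions to the critical Lane--Emden system,
\emph{arXiv:2610.27875} (2026).

\bibitem{Hang2007}
F. Hang,
On the integral systems related to Hardy--Littlewood--Sobolev inequality,
\emph{Math. Res. Lett.} \textbf{14} (2007), 373--383.

\bibitem{HuLongZou2026}
H. Hu, Z. Long, and W. Zou,
Weighted potential and Green systems with Dini coefficients and primitive growth,
\emph{arXiv:2610.26656} (2026).

\bibitem{HulshofVanderVorst1996}
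J. Hulshof and R. C. A. M. van der Vorst,
Asymptotic behaviour of ground states,
\emph{Proc. Amer. Math. Soc.} \textbf{124} (1996), 2423--2431.

\bibitem{Le2026}
P. Le,
The polyharmonic H\'enon--Lane--Emden conjecture,
\emph{arXiv:2611.02448} (2026).

\bibitem{LeiLi2013}
Y. Lei and C. Li,
Decay properties of the Hardy--Littlewood--Sobolev systems of the Lane--Emden type,
\emph{arXiv:1302.5567} (2013).

\bibitem{LiLuZhang2026}
K. Li, Haoyang Lu, and Z. Zhang,
The fractional H\'enon--Lane--Emden conjecture and some critical nonexistence phenomena,
\emph{arXiv:2610.22802} (2026).

\bibitem{Li1995}
Y. Y. Li,
Prescribing scalar curvature on $S^n$ and related problems, Part I,
\emph{J. Differential Equations} \textbf{120} (1995), 319--410.

\bibitem{Li2004}
Y. Y. Li,
Remark on some conformally invariant integral equations: the method of moving spheres,
\emph{J. Eur. Math. Soc.} \textbf{6} (2004), 153--180.

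\bibitem{Lieb1983}
E. H. Lieb,
Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities,
\emph{Ann. of Math. (2)} \textbf{118} (1983), 349--374.

\bibitem{Lu2026}
Hanwen Lu,
Uniqueness of extremizers and convergence of the Euler--Lagrange iteration for the critical Hardy--Littlewood--Sobolev inequality,
\emph{arXiv:2611.08222} (2026).

\bibitem{MeiWei2026}
L. Mei and J. Wei,
A proof of the fractional Lane--Emden conjecture,
\emph{arXiv:2610.10188} (2026).

\bibitem{OpenAI2026}
OpenAI,
\emph{The Subcritical H\'enon--Lane--Emden Conjecture},
preprint, September 24, 2026, \url{https://github.com/openai/math}.

\bibitem{PQS2007}
P. Pol\'a\v{c}ik, P. Quittner, and P. Souplet,
Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part I: Elliptic equations and systems,
\emph{Duke Math. J.} \textbf{139} (2007), 555--579.

\bibitem{Simon1997}
L. Simon,
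Schauder estimates by scaling,
\emph{Calc. Var. Partial Differential Equations} \textbf{5} (1997), 391--407.

\bibitem{Zou1995}
H. Zou,
Symmetry of positive solutions of $\Delta u+u^p=0$ in $\R^n$,
\emph{J. Differential Equations} \textbf{120} (1995), 46--88.

\end{thebibliography}
\end{document}
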